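\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
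\DeclareMathOperator{\tr}{tr}

\title{Hypoellipticity of Fully Second-order Equations\\ in the Wasserstein Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a H\"ormander theorem on the space of probability measures over the torus, in every dimension. We consider mean field dynamics with an analytic interaction, an idiosyncratic noise, and finitely many common noises whose vector fields satisfy a Lie bracket condition. Two common Brownian motions of arbitrarily small intensity are enough. We show that the semigroup of the conditional law maps bounded Borel functions to smooth functions, with a bound whose exponent is sharp in small time up to logarithms. It follows that continuous viscosity solutions of the associated Kolmogorov equation, and of a class of Hamilton-Jacobi-Bellman equations, are classical. It also follows, for every such interaction, that the conditional law is exponentially ergodic in total variation and that weak propagation of chaos holds at rate $1/N$ uniformly in time. The proof combines a quantitative H\"ormander estimate for long brackets with an iteration of Lebeau-Robbiano type.
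\end{abstract}

\section{Introduction}
This paper proves interior regularity for the following equation on $(0,T)\times\cP(\T)$:
\begin{equation}\label{HJB}
\partial_tv(t,\mu)+\cL v(t,\mu)+f(\mu)+\frac\lambda2\sum_{j=1}^{d_0}\Big(\int_{\T}\sigma_j(x)\cdot\partial_\mu v(t,\mu)(x)\,\mu(dx)\Big)^2=0 .
\end{equation}
Here $\lambda\ge0$, $\partial_\mu$ is the $L$-derivative, and $\cL$ is the fully second-order operator
\begin{align}
\cL v(\mu)={}&\int_{\T}\Big\{\Big(b(x,\mu)+\frac12\sum_j(\sigma_j\cdot\nabla)\sigma_j(x)\Big)\cdot\partial_\mu v(\mu)(x)\nonumber\\
&\qquad+\tr\Big[\Big(\nu I_d+\frac12\sum_j\sigma_j\sigma_j^\top(x)\Big)\nabla_x\partial_\mu v(\mu)(x)\Big]\Big\}\mu(dx)\nonumber\\
&+\frac12\sum_j\iint\sigma_j(x)\cdot\partial^2_\mu v(\mu)(x,y)\,\sigma_j(y)\,\mu(dx)\mu(dy).\label{gen}
\end{align}
This operator generates the conditional law $\mu_t$ of a McKean-Vlasov diffusion with drift $b$, idiosyncratic diffusivity $\nu>0$ and common noise fields $\sigma_1,\dots,\sigma_{d_0}$. We write $P_t$ for its semigroup. Equation \eqref{HJB} is the Kolmogorov equation when $\lambda=0$. When $\lambda>0$ it is the Hamilton-Jacobi-Bellman (HJB) equation of a planner who steers the population along the fields $\sigma_j$.

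The operator $\cL$ diffuses in only $d_0$ directions of an infinite-dimensional space. Our main result, Theorem \ref{thm:main}, is that it is smoothing nonetheless. If the $\sigma_j$ generate the Lie algebra of trigonometric vector fields, then for every $k$ and every bounded Borel function $\Phi$ on $\cP(\T)$,
\begin{equation}\label{intro:main}
\|P_t\Phi\|_{C^k}\le\exp\Big(\frac Ct\log^4\frac et\Big)\sup|\Phi|,\qquad 0<t\le1 .
\end{equation}
In particular $P_t$ is strong Feller. The condition on the noise does not involve $b$, $\nu$ or the intensity, and it can be met with $d_0=2$ in every dimension. The order $1/t$ in the exponent cannot be improved, and the result fails without the idiosyncratic noise or with an additive common noise; see Remarks \ref{rem:sharp} and \ref{rem:nec}. We draw three consequences. Every continuous viscosity solution of \eqref{HJB} is classical (Theorem \ref{thm:visc}). The process $\mu_t$ has a unique invariant law and converges to it exponentially fast in total variation, even if the model without common noise has several stationary states (Theorem \ref{thm:erg}). Finally, the $N$-particle system approximates $\mu_t$ with a weak error $O(1/N)$, uniformly in time (Theorem \ref{thm:poc}).

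Second-order equations in the Wasserstein space have mostly been studied through viscosity solutions. For additive common noise we refer to \cite{BEZ,DJS,BEHZ25}. Our starting point is the work of Bayraktar, Cheung, Ekren, Qiu, Tai and Zhang \cite{BCEQTZ}, who proved well-posedness for HJB equations containing the state-dependent term in the last line of \eqref{gen}. A comparison principle for state- and law-dependent common noise was then obtained in \cite{BEHZ26}. Classical solutions have been constructed by propagating the regularity of the data \cite{BLPR,CDLL,DM}. The idiosyncratic noise regularizes $\partial_\mu v(\mu)(x)$ in $x$ \cite{CM,CF}, but by itself it cannot smooth a general function of $\mu$, because the flow of laws is then deterministic. Estimate \eqref{intro:main} shows that the state dependence of the common noise, which is the main difficulty in \cite{BCEQTZ}, creates regularity in the measure variable.

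The search for smoothing diffusions on the Wasserstein space has so far centered on infinite-dimensional noises and $d=1$. The closest result is due to Delarue and Hammersley \cite{DH}, whose rearranged stochastic heat equation maps bounded functions on $\cP_2(\R)$ to Lipschitz functions. Delarue and Ouknine \cite{DO} applied it to mean field games and pointed to the lack of an extension to higher dimensions. Marx \cite{Marx1,Marx2} obtained regularization results and a Bismut-Elworthy inequality in smooth directions for transport noises in dimension one. The singularity at $t=0$ in \cite{DH} is integrable, whereas ours is not and, by Remark \ref{rem:sharp}, cannot be.

Viewed as a statement on stochastic PDEs, \eqref{intro:main} is an infinite-dimensional form of H\"ormander's theorem \cite{Hor}. With finitely many noises, bracket conditions are known to give densities for finite-dimensional projections \cite{Ocone,HM11} and the asymptotic strong Feller property of Hairer and Mattingly \cite{HM06,HM11}. The strong Feller property itself is known when all high modes are forced \cite{EH}. For linear equations with additive noise it is equivalent to null controllability \cite{DZ}. We know of no earlier stochastic PDE for which it has been derived from a Lie bracket condition on finitely many noises.

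Our proof rests on a small-time version of the Hairer-Mattingly inequality,
\begin{equation}\label{intro:block}
\sup|DP_\tau\Phi|\le\exp\big(C\tau^{-1}\log^2\tau\big)\sup|\Phi|+e^{-1/\tau}\sup|D\Phi| .
\end{equation}
The last term contracts at rate $\tau^{-2}$ per unit time, while the logarithm of the cost is only about $\tau^{-1}$. We can therefore remove the last term by chaining infinitely many intervals of finite total length. This device comes from the controllability theory of the heat equation \cite{LR,Miller,CN}.

To prove \eqref{intro:block} we must reach frequencies of order $1/\tau$, with brackets of comparable length $\ell$, at a cost $\ell^{C\ell}$. Norris's lemma \cite{Norris} loses a fixed power at each bracket, so it would give a doubly exponential cost. Instead we expand to order $2\ell$, isolate one coefficient of one Wiener chaos, and apply the Carbery-Wright inequality \cite{CW}. Stochastic Taylor expansions on many short intervals were used in finite dimensions by Kusuoka and Stroock \cite{KS}; the issue here is the dependence on $\ell$ and on the dimension. Propagation of smallness for analytic functions makes the estimate uniform in $\mu$, with no global lower bound on its density. We then integrate by parts as in Bismut \cite{Bismut}, with the regularized inverse of \cite{HM06}.

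Ergodicity under common noise has been studied for additive noise and particular interactions in \cite{DTM}. Uniform-in-time weak propagation of chaos was proved by Delarue and Tse \cite{DT} under stability conditions on the limiting equation, and we use their way of deducing it from the decay of derivatives. Our results are limited to the torus and to analytic pair interactions. We make no claim on Hamiltonians in which each agent has its own control, as in \cite{BCEQTZ}.

Section \ref{sec:prelim} contains the setting and the basic estimates. Section \ref{sec:approx} proves the quantitative H\"ormander estimate through a finite-dimensional approximation. Section \ref{sec:reg} proves \eqref{intro:main} and its consequences. Three technical proofs are given in the Appendix.

\section{Preliminaries}\label{sec:prelim}
We write $\T=\R^d/\Z^d$ and $\cP=\cP(\T)$, which is compact for the Wasserstein distance $\cW_1$. A measure is identified with its density when it has one, so $1$ denotes Lebesgue measure. We set $E_n(x)=e^{2\pi\mathrm i\,n\cdot x}$ for $n\in\Z^d$. The canonical basis of $\R^d$ is $e_1,\dots,e_d$, and $\langle\varphi,\eta\rangle$ is the pairing that extends $\int\varphi\eta\,dx$. A repeated index $j$ is summed over $1,\dots,d_0$. The notation $\|\cdot\|_{L^q}$ always refers to the probability space.

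\subsection{Differentiation and Compactness}
For $s\in\R$, let $\cH_s$ be the Hilbert space of real formal Fourier series with
\[
\|\eta\|_s^2:=\sum_ne^{2s|n|}|\hat\eta(n)|^2<\infty,
\]
and let $\cH_s^\circ$ be the subspace where $\hat\eta(0)=0$. For $a>0$ the set $\cP$ is bounded in $\cH_{-a}$, and $\|\mu-\mu'\|_{-a}\le C_a\cW_1(\mu,\mu')$.

\begin{definition}
A function $\Phi:\cP\to\R$ belongs to $C^k_a$ if, for $0\le l\le k$, there are continuous maps $D^l\Phi$ from $\cP$ to the bounded symmetric $l$-linear forms on $\cH^\circ_{-2a}$ such that $D^0\Phi=\Phi$ and, for $l<k$,
\begin{equation}\label{ftc}
D^l\Phi(\mu')-D^l\Phi(\mu)=\int_0^1D^{l+1}\Phi\big(\mu+r(\mu'-\mu)\big)(\mu'-\mu,\cdot)\,dr .
\end{equation}
We set $[\Phi]_l=\sup_\mu\|D^l\Phi(\mu)\|$ and $\|\Phi\|_{C^k}=\max_{l\le k}[\Phi]_l$. Finally, $C^\infty(\cP):=\bigcap_k\bigcup_{a>0}C^k_a$.
\end{definition}

The derivatives are unique, since $\cP-\mu$ spans a dense subspace of $\cH^\circ_{-2a}$. The class $C^k_a$ grows as $a$ decreases. It contains the polynomials in finitely many Fourier coefficients of $\mu$, which are dense in $C(\cP)$. A function in $C^2_a$ has the $L$-derivatives
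\[
\partial_\mu\Phi(\mu)(x)=\nabla_xD\Phi(\mu)(\delta_x-1),\qquad
\partial^2_\mu\Phi(\mu)(x,y)=\nabla_x\nabla_yD^2\Phi(\mu)(\delta_x-1,\delta_y-1),
\]
and these are analytic in $x$ and $y$.

\begin{lemma}\label{lem:compact}
Let $\mathfrak B_k(R)$ be the set of $\Phi\in C^k_a$ such that $\|\Phi\|_{C^k}\le R$ and $D^k\Phi$ is $R$-Lipschitz for $\|\cdot\|_{-2a}$. If a sequence in $\mathfrak B_k(R)$ converges pointwise to $\Phi$, then $\Phi\in\mathfrak B_k(R)$, and the derivatives converge at every point and in all directions.
\end{lemma}
\begin{proof}
The derivatives of order $l\le k$ are bounded and equi-Lipschitz functions of $(\mu,\eta_1,\dots,\eta_l)$ on bounded sets. By separability they converge pointwise along a subsequence. The bounds and \eqref{ftc} pass to the limit. Uniqueness of derivatives gives convergence of the whole sequence.
\end{proof}

\subsection{Problem Formulation}
The following two assumptions hold throughout the paper.

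\begin{assumption}\label{ass:A}
We have $\nu>0$ and $b(x,\mu)=\int\kappa(x,y)\mu(dy)$, where $\kappa:\T\times\T\to\R^d$ is real analytic.
\end{assumption}

\begin{assumption}\label{ass:B}
The vector fields $\sigma_1,\dots,\sigma_{d_0}$ are trigonometric polynomials. The Lie algebra that they generate contains $\cos(2\pi n\cdot x)e_l$ and $\sin(2\pi n\cdot x)e_l$ for all $l$ and all $n$ with $|n|_1:=\sum_i|n_i|\le2$.
\end{assumption}

Assumption \ref{ass:B} is a finite algebraic condition, but it has a quantitative consequence. By a bracket of length $q+1$ we mean a field $[\sigma_{j_q},[\dots,[\sigma_{j_1},\sigma_{j_0}]]]$.

\begin{lemma}\label{lem:lie}
\textup{(1)} For all $n$ and $l$, the field $E_ne_l$ is a complex linear combination of brackets of length at most $C(1+|n|)$. The moduli of the coefficients sum to at most $C^{1+|n|}$.

\textup{(2)} Let $\omega\in\R^d$ have rationally independent coordinates. Assumption \ref{ass:B} holds with $d_0=2$ for any nonzero multiples of
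\[
\sigma_1=\omega,\qquad\sigma_2(x)=\sum_{l=1}^d\Big[(\cos2\pi x_l+\cos4\pi x_l)\,e_l+\sum_{i\ne l}\cos\big(2\pi(i+2)x_l\big)e_i\Big].
\]
\end{lemma}

The proof is in the Appendix. We use the standard Crandall-Lions notion of solution. A function $\varphi(t,\mu)$ is of class $C^{1,2}$ if $\varphi$, $\partial_t\varphi$, $\partial_\mu\varphi$, $\nabla_x\partial_\mu\varphi$ and $\partial^2_\mu\varphi$ exist and are jointly continuous.

\begin{definition}\label{def:visc}
A continuous function $v$ on $(0,T)\times\cP$ is a viscosity subsolution (resp.\ supersolution) of \eqref{HJB} if the following holds. Whenever $\varphi$ is of class $C^{1,2}$ near $(t,\mu)$ and $v-\varphi$ has a local maximum (resp.\ minimum) equal to $0$ there, the left side of \eqref{HJB} evaluated on $\varphi$ at $(t,\mu)$ is nonnegative (resp.\ nonpositive). A viscosity solution has both properties.
\end{definition}

\subsection{Associated Mean Field Dynamics}\label{sec:dyn}
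Let $B$ and $W$ be independent Brownian motions in $\R^d$ and $\R^{d_0}$, and let $X_0$ be independent of them with law $\mu$. The equation
\begin{equation}\label{MKV}
dX_t=b(X_t,\mu_t)\,dt+\sqrt{2\nu}\,dB_t+\sigma_j(X_t)\circ dW^j_t,\qquad\mu_t=\mathrm{Law}(X_t\,|\,W),
\end{equation}
has Lipschitz coefficients. It therefore has a unique strong solution, and $\mu_t$ is a continuous Markov process adapted to the filtration $(\mathcal F_t)$ of $W$; see \cite{CD}. Set
\[
S_j\varphi=\sigma_j\cdot\nabla\varphi,\quad A_j\eta=-\dv(\sigma_j\eta),\quad\cA=\nu\Delta+\tfrac12A_jA_j,\quad\cB(\eta,\eta')=-\dv\big(\eta\,b(\cdot,\eta')\big).
\]
Then $S_j$ is the adjoint of $A_j$, and It\^o's formula gives
\begin{equation}\label{SPDE}
d\mu_t=\big[\cA\mu_t+\cB(\mu_t,\mu_t)\big]dt+A_j\mu_t\,dW^j_t,\qquad\mu_0=\mu .
\end{equation}
The linearized equation with source $\dv g$ is
\begin{equation}\label{lin}
d\eta_t=\big[L_{\mu_t}\eta_t+\dv g_t\big]dt+A_j\eta_t\,dW_t^j,\qquad L_\mu\eta:=\cA\eta+\cB(\eta,\mu)+\cB(\mu,\eta).
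\end{equation}
It preserves the mean. We write $J_t\eta$ for its solution with $g=0$ and $\eta_0=\eta$.

Let $P_t(\mu,\cdot)$ be the law of $\mu_t$. Given a potential $U\in C^\infty(\cP)$, we define the semigroup
\[
Q_t\Phi(\mu)=\E\big[w_t\Phi(\mu_t)\big],\qquad w_t=\exp\int_0^tU(\mu_r)\,dr,
\]
which equals $P_t$ when $U=0$. For $f\in C^\infty(\cP)$ and a bounded Borel terminal reward $G$, the value function is
\begin{equation}\label{value}
v(t,\cdot)=\begin{cases}P_{T-t}G+\int_0^{T-t}P_rf\,dr,&\lambda=0,\\[1mm]
\lambda^{-1}\log Q_{T-t}e^{\lambda G}\quad\text{with }U=\lambda f,&\lambda>0.\end{cases}
\end{equation}
For $\lambda>0$ the name is justified by the Bou\'e-Dupuis formula \cite{BD}. It identifies $v$ with the supremum of $\E[\int_t^T(f(\mu_r)-|\alpha_r|^2/(2\lambda))dr+G(\mu_T)]$ when an $(\mathcal F_r)$-adapted control adds the drift $\sigma_j(X_r)\alpha^j_r$ to \eqref{MKV}.

Fix $a_0\in(0,1]$ with $\sum e^{2a_0(|n|+|n'|)}|\hat\kappa(n,n')|<\infty$, and put $|c|_*=\sum_ne^{a_0|n|}|\hat c(n)|$ for a vector field $c$. Then
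\begin{equation}\label{prod}
|b(\cdot,\eta)|_*\le C\|\eta\|_{-a_0},\qquad\|c\,\eta\|_s\le|c|_*\|\eta\|_s\quad\text{for }|s|\le a_0 .
\end{equation}

\begin{lemma}\label{lem:linear}
For every $p\ge2$ there is $a_p\in(0,a_0]$ with the following property. Let $\tau\le1$, and let $s:[0,\tau]\to[-a_p,a_p]$ be affine with slope $s'\ge0$. Let $c$, $H$, $g$ be progressively measurable. Suppose that $|c_t|_*\le R$ and that $H_t$ is linear with norm at most $R$ from $\cH_r$ to $\cH_r^d$ for all $r\in[s(0),s(\tau)]$. Then the equation
\[
d\eta_t=\big[\cA\eta_t+\dv(c_t\eta_t+H_t\eta_t+g_t)\big]dt+A_j\eta_t\,dW^j_t
\]
has a unique variational solution in $\cH_{s(0)}$, and for $2\le q\le p$,
\[
\sup_{t\le\tau}\big\|\|\eta_t\|_{s(t)}\big\|_{L^q}\le Ce^{Cs'^2\tau}\Big(\|\eta_0\|_{s(0)}+\sup_{t\le\tau}\big\|\|g_t\|_{s(t)}\big\|_{L^q}\Big),
\]
provided the right side is finite. The constant $C$ depends only on $p$, $R$ and the data.
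\end{lemma}

\noindent\textbf{Convention.} We fix an integer $k_0\ge1$ and set $p=100k_0$, which is enough for every use of H\"older's inequality below. We fix $a>0$ with $2a\le a_p$ and $U\in C^{k_0}_a$. The letter $k$ denotes any integer in $[1,k_0]$. Constants may depend on $k_0$, $a$, $U$ and the data, but never on $\mu$ or $\Phi$.

\medskip
By \eqref{prod}, Lemma \ref{lem:linear} applies to \eqref{lin} when $-2a\le s(t)\le-a$, with $c_t=-b(\cdot,\mu_t)$ and $H_t\eta=-\mu_tb(\cdot,\eta)$. It applies to \eqref{SPDE} with $H=0$, and then $s(t)$ may also be positive. Thus, for $t\in(0,1]$ and $s\in\{-2a,-a\}$,
\begin{align}
\big\|\|J_t\eta\|_s\big\|_{L^p}&\le C\|\eta\|_s,&\big\|\|J_t\eta\|_{-a}\big\|_{L^p}&\le e^{C/t}\|\eta\|_{-2a},\label{Jbounds}\\
\E\|\mu_t\|_a^2&\le C\|\mu\|_a^2,&\E\|\mu_t\|_a^2&\le e^{C/t}.\label{mubounds}
\end{align}

\begin{lemma}\label{lem:flow}
For $t\le1$, the operator $Q_t$ maps $C^k_a$ into itself, and $\|Q_t\Phi\|_{C^k}\le C\|\Phi\|_{C^k}$. Moreover,
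\[
\Big|D^kQ_t\Phi(\mu)(\eta_1,\dots,\eta_k)-\E\big[w_tD^k\Phi(\mu_t)(J_t\eta_1,\dots,J_t\eta_k)\big]\Big|\le C\|\Phi\|_{C^{k-1}}\prod_i\|\eta_i\|_{-2a}.
\]
\end{lemma}

Lemmas \ref{lem:linear} and \ref{lem:flow} are proved in the Appendix.

\section{Finite-dimensional Approximations and a H\"ormander Estimate}\label{sec:approx}
In this section we show that a perturbation of the initial measure can be cancelled almost completely by a perturbation of $W$ on a very short interval. We fix $M\ge1$ and let $K$ be a large parameter. Constants may also depend on $M$, but not on $K$. Every statement is meant for all sufficiently large $K$. We shall often use that $e^{-cK^2}$ is negligible compared with $\exp(-CK\log^2K)$.

\subsection{Approximation of the Adjoint Equation}
The adjoint of \eqref{lin} is ill-posed forward in time, so we truncate it. Let $\cE$ be the space of real trigonometric polynomials with frequencies $0<|n|\le K^2$, and let $\pi$ be the Fourier projection onto $\cE$. Its dimension $d_K$ is at most $CK^{2d}$. The adjoint of $L_\mu$ is
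\[
L_\mu^*\varphi=\nu\Delta\varphi+\tfrac12S_jS_j\varphi+b(\cdot,\mu)\cdot\nabla\varphi+\int\kappa(y,\cdot)\cdot\nabla\varphi(y)\,\mu(dy).
\]
Define the linear maps $\Psi_t:\cE\to\cE$ by $\Psi_0=I$ and
\begin{equation}\label{Psi}
d\Psi_t=\pi\big(S_j\pi S_j-L^*_{\mu_t}\big)\Psi_t\,dt-\pi S_j\Psi_t\,dW^j_t .
\end{equation}
The coefficients have operator norm at most $K^C$ for both $\|\cdot\|_0$ and $\|\cdot\|_{2a}$. Let $\theta$ be the first time at which $\Psi_t-I$ has operator norm $1/2$ for one of these two norms.

Fix an orthonormal basis $(\varphi_i)_{i\le d_K}$ of $(\cE,\|\cdot\|_{2a})$, and write $\psi^z=\sum_iz_i\varphi_i$ for $z\in\R^{d_K}$. Set
\[
\Lambda_t\eta=\big(\langle\Psi_t\varphi_i,\eta\rangle\big)_{i\le d_K},\qquad Y^j_t=\Lambda_tA_j\mu_t .
\]
Then $z\cdot Y_t^j=\langle S_j\Psi_t\psi^z,\mu_t\rangle$. In particular $|Y^j_t|\le C$ for $t\le\theta$.

\begin{lemma}\label{lem:adjoint}
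There is $C_0\ge2$ such that the following holds for $\tau\le K^{-C_0}$.

\textup{(1)} For both operator norms, $\sup_{t\le\tau}\|\,\|\Psi_t\|\,\|_{L^p}\le K^C$. Moreover, $\PP(\theta\le\tau)\le e^{-K^2}$.

\textup{(2)} If $\eta$ solves \eqref{lin} with $\eta_0\in\cH^\circ_{-a}$ and $\|\eta_0\|_{-a}+\sup_t\|g_t\|_{-a}\le1$, then
\[
\Big\|\Lambda_\tau\eta_\tau-\Lambda_0\eta_0-\int_0^\tau\Lambda_t\dv g_t\,dt\Big\|_{L^2}\le K^Ce^{-aK^2}.
\]
\end{lemma}
\begin{proof}
The moment bound follows from Gronwall's lemma. Before time $\theta$, the entries of $\Psi_t$ in an orthonormal basis of either norm have drift and volatility at most $K^C$. On $\{\theta\le\tau\}$ one of them moves by at least $1/(2d_K)$. By the exponential martingale inequality this has probability at most $K^C\exp(-K^{-C}/\tau)$, which proves (1) if $C_0$ is large.

For (2), let $\psi_t=\Psi_t\varphi_i$. It\^o's formula gives
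\[
d\langle\psi_t,\eta_t\rangle=\langle\psi_t,\dv g_t\rangle dt+\big\langle(I-\pi)(L^*_{\mu_t}-S_j\pi S_j)\psi_t,\eta_t\big\rangle dt+\big\langle(I-\pi)S_j\psi_t,\eta_t\big\rangle dW_t^j .
\]
Since $\eta_t$ has mean zero, $|\langle(I-\pi)\varphi,\eta_t\rangle|\le e^{-aK^2}\|\varphi\|_{2a}\|\eta_t\|_{-a}$. The claim follows from (1) and Lemma \ref{lem:linear}.
\end{proof}

\subsection{Non-degeneracy of the Covariance Matrix}
We call a pair $(\mu,\psi)\in\cP\times\cE$ \emph{admissible} if
\[
\|\mu\|_a\le e^{K^2},\qquad\|\psi\|_{2a}\le2,\qquad\|\psi\|_0\ge e^{-3MK}.
\]
We first show that a bracket of moderate length detects every admissible pair.

\begin{lemma}\label{lem:detect}
There is $C_1\ge1$ such that, with $\ell:=\lceil C_1K\log K\rceil$, the following holds. For every admissible $(\mu,\psi)$, some bracket $\varsigma$ of length at most $\ell$ satisfies $|\langle\varsigma\cdot\nabla\psi,\mu\rangle|\ge2K^{-\ell}$.
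\end{lemma}
\begin{proof}
Since $|\hat\mu(n)|\le\min(1,e^{K^2-a|n|})$, the density of $\mu$ is $K^C$-Lipschitz. Its maximum is at least $1$. Hence $\mu\ge1/2$ on a ball $B(x_0,r)$ with $r=K^{-C}$, for some $C\ge1$.

The function $\nabla\psi$ extends holomorphically to $\{|\mathrm{Im}\,x|<a'\}$, where $a'=a/(2\pi)$, and it is bounded there by $C$. By Poincar\'e's inequality there are $x_1$ and $l$ with $|\partial_l\psi(x_1)|\ge ce^{-3MK}$. Write $x_1=x_0+\zeta_1e$ with $|e|=1$ and $0\le\zeta_1\le\sqrt d$. In the variable $w=\tanh(\pi\zeta/(4a'))$, the function $\partial_l\psi(x_0+\zeta e)$ becomes a holomorphic function $F$ on the unit disc, bounded by $C$. The point $\zeta_1$ becomes $w_1\in[0,1-c_1]$ for a constant $c_1\in(0,1/2)$. The segment $[0,r/2]$ becomes $[0,r']$, with $r'$ comparable to $r$.

Interpolate $F$ by a polynomial at the $q$ nodes $ir'/q$, $1\le i\le q$. We bound the polynomial by Lagrange's formula and the error by Hermite's formula on the circle $|w|=1-c_1/4$. This gives
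\[
ce^{-3MK}\le|F(w_1)|\le q\Big(\frac q{r'}\Big)^q\sup_{[0,r']}|F|+C\Big(\frac{1-c_1}{1-c_1/2}\Big)^q .
\]
Taking $q=\lceil CK\rceil$ with $C$ large, we obtain $\sup_{B(x_0,r/2)}|\nabla\psi|\ge e^{-CK\log K}$. Since $\nabla\psi$ is $C$-Lipschitz, it follows that
\[
e^{-CK\log K}\le\int|\nabla\psi|^2d\mu=\sum_{n,l}\widehat{\partial_l\psi}(n)\,\langle E_n\partial_l\psi,\mu\rangle .
\]
The coefficients $\widehat{\partial_l\psi}(n)$ are bounded by $Ce^{-a|n|}$. So the terms with $|n|>C'K\log K$ contribute less than half of the left side if $C'$ is large. Hence $|\langle E_n\partial_l\psi,\mu\rangle|\ge e^{-CK\log K}$ for some $l$ and some $|n|\le C'K\log K$. By Lemma \ref{lem:lie}(1), a bracket of length at most $C_1K\log K$ satisfies $|\langle\varsigma\cdot\nabla\psi,\mu\rangle|\ge e^{-CK\log K}$. This exceeds $2K^{-\ell}$ for large $K$.
\end{proof}

We shall use the inequality of Carbery and Wright \cite[Theorem 8]{CW}. It gives a universal constant $C_{\rm CW}$ such that every nonzero polynomial $\Xi$ of degree at most $q$ in finitely many Gaussian variables satisfies
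\begin{equation}\label{CW}
\PP\big(|\Xi|\le\epsilon\|\Xi\|_{L^2}\big)\le C_{\rm CW}\,q\,\epsilon^{1/q},\qquad\epsilon>0 .
\end{equation}
By approximation in $L^2$, the same holds on the sum of the Wiener chaoses of order at most $q$; see \cite{NP}. The next lemma is the main step of the proof.

\begin{lemma}\label{lem:smallball}
There is $\gamma_0$ such that the following holds for each fixed $\gamma\ge\gamma_0$, with $h=K^{-\gamma}$. If $(\mu,\psi)$ is admissible, $\mu_0=\mu$ and $\psi_t=\Psi_t\psi$, then
\[
\PP\Big(\sum_j\int_0^h\langle S_j\psi_t,\mu_t\rangle^2dt\ge h^{2\ell}\Big)\ge\frac12 .
\]
\end{lemma}
\begin{proof}
The constants in this proof do not depend on $\gamma$, and we take $\gamma_0\ge C_0$. Let $\varsigma=[\sigma_{j_q},[\dots,[\sigma_{j_1},\sigma_{j_0}]]]$, with $q+1\le\ell$, be given by Lemma \ref{lem:detect}. Set $F_0(\mu,\psi)=\langle S_{j_0}\psi,\mu\rangle$.

\medskip\noindent\textbf{Step 1. Taylor expansion.}
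Put $m_n=\langle E_n,\mu\rangle$. We consider series $F$ of monomials $\hat\psi(n')\,m_{n_1}\cdots m_{n_i}$, and we call $\omega=|n_1|+\dots+|n_i|$ the weight of such a monomial. For $0\le s\le K^{-2}$, let $|F|_s$ be the sum of the moduli of the coefficients, each multiplied by $e^{s\omega}$. Since $|m_n|\le1$, we have $|F(\mu,\psi)|\le|F|_0\|\psi\|_0$. Also $|F_0|_s\le K^C$.

By \eqref{SPDE} and Assumption \ref{ass:A}, the drift and the volatilities of $m_n$ are series in the variables $m$, with norms at most $C|n|^2e^{s|n|}$ and $C|n|e^{s|n|}$ respectively. By \eqref{Psi}, those of $\hat\psi(n')$ have norm at most $K^C$. It\^o's formula therefore gives
\[
dF(\mu_t,\psi_t)=V_0F(\mu_t,\psi_t)\,dt+V_jF(\mu_t,\psi_t)\,dW^j_t ,
\]
where each of the operators $V_0,\dots,V_{d_0}$ maps a monomial of weight $\omega$ to a series of norm at most $K^C(1+\omega)^2e^{s\omega}$. Hence each maps $|\cdot|_s$ to $|\cdot|_{\tilde s}$ with norm at most $K^C(s-\tilde s)^{-2}$, for $\tilde s<s$. The formula extends from monomials to series with $|F|_s<\infty$ for some $s>0$ by absolute convergence.

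For a word $I=(i_1,\dots,i_r)$ in the letters $0,\dots,d_0$, put $V_I=V_{i_r}\cdots V_{i_1}$. Decreasing $s$ from $K^{-2}$ to $0$ in $2\ell$ equal steps, we get
\[
|V_IF_0|_0\le K^{C\ell}\qquad\text{for }|I|\le2\ell .
\]
Iterating It\^o's formula $2\ell$ times gives
\[
F_0(\mu_t,\psi_t)=Z_t+R_t,\qquad Z_t=\sum_{|I|<2\ell}V_IF_0(\mu,\psi)\,\mathcal I_I(t).
\]
Here $\mathcal I_I$ is the iterated It\^o integral attached to $I$, the letter $0$ standing for $dt$. The remainder is a sum of $(d_0+1)^{2\ell}$ iterated integrals of order $2\ell$, with integrands $V_IF_0(\mu_r,\psi_r)$. Each integration on $[0,h]$ gains a factor $h^{1/2}$ in $L^2$. By Lemma \ref{lem:adjoint}(1),
\begin{equation}\label{rem}
\E\int_0^hR_t^2\,dt\le K^{C\ell}h^{2\ell}.
\end{equation}

\medskip\noindent\textbf{Step 2. One coefficient is not small.}
Let $I_*=(j_1,\dots,j_q)$. For a linear operator $O$ on trigonometric polynomials and $j\ge1$,
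\[
V_j\langle O\psi,\mu\rangle=\big\langle(S_jO-O\pi S_j)\psi,\mu\big\rangle .
\]
Without the projections, iterating this identity would give $V_{I_*}F_0=\langle\varsigma\cdot\nabla\psi,\mu\rangle$. Split $\psi$ into its frequencies up to $K^2/2$ and the rest. Each $S_j$ moves frequencies by at most $C$, and $C\ell\le K^2/2$. So on the first part the projections only remove constants, which the next operator $S_j$ annihilates anyway. The second part has $\|\cdot\|_0$-norm at most $2e^{-aK^2}$, and it contributes at most $K^{C\ell}e^{-aK^2}$ to either expression. Therefore
\begin{equation}\label{coef}
|V_{I_*}F_0(\mu,\psi)|\ge K^{-\ell}.
\end{equation}

\medskip\noindent\textbf{Step 3. Lower bound in mean.}
Iterated integrals whose words differ after deletion of the zeros are orthogonal. Consider the words that reduce to $I_*$, and integrate out their $dt$ variables. Their total contribution to $Z_t$ is
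\[
\int_{0<t_1<\dots<t_q<t}\mathsf p(t_1,t_2-t_1,\dots,t-t_q)\,dW^{j_q}_{t_1}\cdots dW^{j_1}_{t_q},
\]
where $\mathsf p$ is a polynomial in $q+1$ variables, of degree less than $2\ell$, with $\mathsf p(0)=V_{I_*}F_0(\mu,\psi)$. As $t$ ranges over $[0,h]$, the arguments of $\mathsf p$ cover the cube $[0,h/\ell]^{q+1}$.

For a polynomial $\mathsf q$ in one variable of degree less than $2\ell$, the Legendre expansion gives $\int_0^L\mathsf q^2\ge L\,\mathsf q(0)^2/(2\ell)^2$. Applying this in each variable and using \eqref{coef}, we obtain
\[
\E\int_0^hZ_t^2\,dt\ge\int_{[0,h/\ell]^{q+1}}\mathsf p^2\ge\Big(\frac h{4\ell^3}\Big)^{q+1}\mathsf p(0)^2\ge K^{-C\ell}h^\ell .
\]

\medskip\noindent\textbf{Step 4. Lower bound in probability.}
The variable $\int_0^hZ_t^2dt$ lies in the sum of the chaoses of order at most $4\ell$. By \eqref{CW} with $\epsilon=(16C_{\rm CW}\ell)^{-4\ell}$, it exceeds $K^{-C\ell}h^\ell$ with probability at least $3/4$. By \eqref{rem}, $\int_0^hR_t^2dt\le4K^{C\ell}h^{2\ell}$ with probability at least $3/4$. If $\gamma_0$ is large, then on the intersection of these events
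\[
\|Z+R\|_{L^2(0,h)}\ge\tfrac12\|Z\|_{L^2(0,h)}\ge h^\ell .\qedhere
\]
\end{proof}

We now fix $\gamma=\max(\gamma_0,C_0+2d+4)$ and set
\[
h=K^{-\gamma},\quad n_K=\lceil K^{2d+3}\rceil,\quad\tau_K=n_Kh\le K^{-C_0},\quad\varepsilon=e^{-MK},\quad\delta=\tfrac12h^{2\ell}.
\]
Note that $\delta\ge\exp(-CK\log^2K)$. The covariance matrix is
\[
\cC=\sum_j\int_0^{\tau_K}Y^j_t\otimes Y^j_t\,dt .
\]

\begin{prop}\label{prop:matrix}
Suppose that $\|\mu\|_a\le e^{K^2/2}$. There is an event $\Omega_K$ with $\PP(\Omega_K^c)\le e^{-K^2/2}$ on which $\theta>\tau_K$ and
\[
z\cdot\cC z\ge\delta|z|^2\qquad\text{for all $z\in\R^{d_K}$ such that }\|\psi^z\|_a\ge\varepsilon|z| .
\]
\end{prop}
\begin{proof}
Let $\mathcal K=\{z:|z|=1,\ \|\psi^z\|_a\ge\varepsilon\}$. For $z\in\mathcal K$, the inequality $\|\psi\|_a^2\le\|\psi\|_0\|\psi\|_{2a}$ gives $\|\psi^z\|_0\ge\varepsilon^2$. Put $t_i=ih$ and
\[
O_i=\{\theta>t_i,\ \|\mu_{t_i}\|_a\le e^{K^2}\}\in\mathcal F_{t_i},\qquad O=\bigcap_{i\le n_K}O_i .
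\]
By Lemma \ref{lem:adjoint}(1) and \eqref{mubounds}, $\PP(O^c)\le K^Ce^{-K^2}$.

Fix $z\in\mathcal K$. On $O_i$ the pair $(\mu_{t_i},\Psi_{t_i}\psi^z)$ is admissible. The process $(\mu_t,\Psi_t\psi^z)$ solves an autonomous system, so Lemma \ref{lem:smallball} applies conditionally on $\mathcal F_{t_i}$. Thus on $O_i$ the interval $[t_i,t_{i+1}]$ contributes at least $2\delta$ to $z\cdot\cC z$ with conditional probability at least $1/2$. By successive conditioning,
\[
\PP\big(O\cap\{z\cdot\cC z<2\delta\}\big)\le2^{-n_K}.
\]
The set $\mathcal K$ contains a $\delta/2$-net with at most $(6/\delta)^{d_K}\le\exp(K^{2d+2})$ points. On $O$ we have $\|\cC\|\le C\tau_K\le1$, so the bound $2\delta$ on the net implies the bound $\delta$ on $\mathcal K$. A union bound concludes the proof.
\end{proof}

\subsection{Integration by Parts}

\begin{prop}\label{prop:ibp}
Suppose that $\|\mu\|_a\le e^{K^2/2}$. For $\Phi\in C^k_a$ and $\eta_1,\dots,\eta_k\in\cH^\circ_{-a}$,
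\[
\big|D^kQ_{\tau_K}\Phi(\mu)(\eta_1,\dots,\eta_k)\big|\le\Big(e^{CK\log^2K}\|\Phi\|_{C^{k-1}}+Ce^{-MK}[\Phi]_k\Big)\prod_i\|\eta_i\|_{-a}.
\]
\end{prop}
\begin{proof}
Write $\tau=\tau_K$ and assume that $\|\eta_i\|_{-a}=1$ for all $i$. Define
\[
\beta=\varepsilon\delta,\qquad z=(\cC+\beta I)^{-1}\Lambda_0\eta_1 .
\]
Then $|z|\le1/\beta\le\exp(CK\log^2K)$.

\medskip\noindent\textbf{Step 1. Variations of the noise.}
For $i\le d_K$, let $u^i$ be the bounded adapted $\R^{d_0}$-valued process with components $u^{i,j}_t=(Y^j_t)_i\mathbf 1_{\{t<\theta\}}$. For a functional $F$ of $W$, let $\partial_iF$ be the derivative at $r=0$ of $F(W+r\int_0^\cdot u^i_tdt)$. Suppose that this derivative exists in $L^2$. Girsanov's theorem shows that
\[
\E\Big[F\Big(W+r\int_0^\cdot u^i_tdt\Big)\exp\Big(-r\int_0^\tau u_t^i\cdot dW_t-\frac{r^2}2\int_0^\tau|u_t^i|^2dt\Big)\Big]
\]
does not depend on $r$. Differentiating gives
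\begin{equation}\label{bismut}
\E[\partial_iF]=\E\Big[F\int_0^\tau u^i_t\cdot dW_t\Big].
\end{equation}

The shift adds the drift $r\sigma_j(x)u^{i,j}_t$ to \eqref{MKV}, so the shifted measure stays in $\cP$. Subtracting equations and applying Lemma \ref{lem:linear}, as in the proof of Lemma \ref{lem:flow}, we see that $\mu_t$ and $J_t\eta_l$ are differentiable in $L^{p/3}(\Omega;\cH_{-a})$, uniformly in $t\le\tau$. Their derivatives start from zero and solve \eqref{lin} with the following sources:
\begin{align*}
\xi^i_t:=\partial_i\mu_t:&\qquad\dv g_t=u^{i,j}_tA_j\mu_t,\\
\partial_i(J_t\eta_l):&\qquad\dv g_t=u^{i,j}_tA_jJ_t\eta_l+\cB(\xi^i_t,J_t\eta_l)+\cB(J_t\eta_l,\xi^i_t).
\end{align*}
They are bounded by $C$ in $L^p(\Omega;\cH_{-a})$ and $L^{p/2}(\Omega;\cH_{-a})$ respectively.

Likewise, $\partial_i\Psi_t$ solves the linear equation \eqref{Psi} with a source whose $\|\cdot\|_{2a}$-operator norm is at most $K^C(1+\|\xi^i_t\|_{-a})\|\Psi_t\|$. Hence $\partial_i\Psi_t$, $\partial_iY^j_t$ and $\partial_i\cC$ are bounded by $K^C$ in $L^8$. Since $\partial_iz=-(\cC+\beta I)^{-1}(\partial_i\cC)z$, we get
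\begin{equation}\label{dz}
\|\partial_iz\|_{L^8}\le K^C\beta^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 2. The residual is small.}
Let $\rho=J_\tau\eta_1-\sum_iz_i\xi^i_\tau$. We claim that
\begin{equation}\label{residual}
\big\|\|\rho\|_{-2a}\big\|_{L^2}\le C\varepsilon .
\end{equation}
The norm of $\rho$ in $L^4(\Omega;\cH_{-a})$ is at most $K^C/\beta$. So the event $\Omega_K^c$ of Proposition \ref{prop:matrix} contributes at most $K^C\beta^{-1}e^{-K^2/8}\le\varepsilon$.

On $\Omega_K$ we have $\theta>\tau$. Lemma \ref{lem:adjoint}(2), applied to $J_t\eta_1$ and to each $\xi^i_t$, gives there
\[
\Lambda_\tau\rho=\Lambda_0\eta_1-\cC z+\mathsf e=\beta z+\mathsf e,\qquad\|\mathsf e\|_{L^2}\le K^C\beta^{-1}e^{-aK^2}\le\varepsilon .
\]
To bound $\beta z$, note that
\[
z\cdot\cC z+\beta|z|^2=\langle\psi^z,\eta_1\rangle\le\|\psi^z\|_a\le|z| .
\]
If $\|\psi^z\|_a<\varepsilon|z|$, this yields $\beta|z|\le\varepsilon$. Otherwise Proposition \ref{prop:matrix} yields $|z|\le1/\delta$, and again $\beta|z|\le\varepsilon$. Finally, $\Psi_\tau^{-1}$ has norm at most $2$ on $\Omega_K$, so on this event
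\[
\|\rho\|_{-2a}\le\|\pi\rho\|_{-2a}+e^{-aK^2}\|\rho\|_{-a}\le2|\Lambda_\tau\rho|+e^{-aK^2}\|\rho\|_{-a}.
\]
This proves \eqref{residual}.

\medskip\noindent\textbf{Step 3. Conclusion.}
Let $F=w_\tau D^{k-1}\Phi(\mu_\tau)(J_\tau\eta_2,\dots,J_\tau\eta_k)$, which means $F=w_\tau\Phi(\mu_\tau)$ if $k=1$. By Step 1 and \eqref{ftc}, $F$ is differentiable in $L^4$, and
\[
\partial_iF=w_\tau D^k\Phi(\mu_\tau)(\xi^i_\tau,J_\tau\eta_2,\dots,J_\tau\eta_k)+R_i,\qquad\|F\|_{L^4}+\|R_i\|_{L^4}\le C\|\Phi\|_{C^{k-1}} .
\]
Applying \eqref{bismut} to each $z_iF$ and summing over $i$, we find
\begin{align*}
\E\big[w_\tau D^k\Phi(\mu_\tau)(J_\tau\eta_1,\dots,J_\tau\eta_k)\big]={}&\E\big[w_\tau D^k\Phi(\mu_\tau)(\rho,J_\tau\eta_2,\dots,J_\tau\eta_k)\big]\\
&+\sum_i\E\Big[F\Big(z_i\int_0^\tau u^i_t\cdot dW_t-\partial_iz_i\Big)-z_iR_i\Big].
\end{align*}
By \eqref{residual} and \eqref{Jbounds}, the first term is at most $C\varepsilon[\Phi]_k$ in absolute value. By \eqref{dz}, the sum is at most $K^C\beta^{-2}\|\Phi\|_{C^{k-1}}$. Lemma \ref{lem:flow} completes the proof.
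\end{proof}

\section{Regularity Theory}\label{sec:reg}

\subsection{Smoothing}
We first remove the restriction on $\mu$ from Proposition \ref{prop:ibp}. The result is inequality \eqref{intro:block} at every order.

\begin{lemma}\label{lem:block}
There is a constant $C_2\ge1$ such that, for all large $K$ and all $\Phi\in C^k_a$,
\[
[Q_{1/K}\Phi]_k\le\Gamma(K)\|\Phi\|_{C^{k-1}}+e^{-K}[\Phi]_k,\qquad\Gamma(K):=\exp(C_2K\log^2K).
\]
\end{lemma}
\begin{proof}
Let $t=1/K-\tau_K\ge1/(2K)$ and $\Phi'=Q_{\tau_K}\Phi$, so that $Q_{1/K}\Phi=Q_t\Phi'$. Let $\mu\in\cP$ and $\|\eta_i\|_{-2a}\le1$. By Lemma \ref{lem:flow}, up to an error $C\|\Phi\|_{C^{k-1}}$ it suffices to estimate
\[
\E\big[w_tD^k\Phi'(\mu_t)(J_t\eta_1,\dots,J_t\eta_k)\big].
\]
By \eqref{mubounds}, the event $\{\|\mu_t\|_a>e^{K^2/2}\}$ has probability at most $e^{CK-K^2}$. It therefore contributes at most $e^{-K^2/4}\|\Phi\|_{C^k}$.

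On the complement we apply Proposition \ref{prop:ibp} at the point $\mu_t$. By \eqref{Jbounds}, $\E[w_t\prod_i\|J_t\eta_i\|_{-a}]\le e^{C_3K}$, where $C_3$ does not depend on $M$. So the complement contributes at most
\[
e^{C_3K}\Big(e^{CK\log^2K}\|\Phi\|_{C^{k-1}}+Ce^{-MK}[\Phi]_k\Big).
\]
The choice $M=C_3+2$ gives the result.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{ass:A} and \ref{ass:B} hold, and let $U\in C^\infty(\cP)$ and $k\ge1$. For every sufficiently small $a>0$ there is a constant $C$ with the following property. For every bounded Borel function $\Phi:\cP\to\R$ and every $t\in(0,1]$, the function $Q_t\Phi$ belongs to $C^k_a$, and
\begin{equation}\label{main}
\|Q_t\Phi\|_{C^k}\le\exp\Big(\frac Ct\log^4\frac et\Big)\sup|\Phi| .
\end{equation}
In particular, $Q_t\Phi\in C^\infty(\cP)$ for all $t>0$, and for all $\mu,\mu'\in\cP$ and $t\in(0,1]$,
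\begin{equation}\label{TV}
\|P_t(\mu,\cdot)-P_t(\mu',\cdot)\|_{\rm TV}\le\exp\Big(\frac Ct\log^4\frac et\Big)\,\cW_1(\mu,\mu').
\end{equation}
\end{theorem}
\begin{proof}
We take $k_0=k+1$ in the convention of Section \ref{sec:dyn}.

\medskip\noindent\textbf{Step 1. Smooth data.}
Let $\Phi\in C^{k_0}_a$ with $|\Phi|\le1$. We prove \eqref{main} at each order $l\le k_0$ by induction. The case $l=0$ is clear. Suppose that it holds at order $l-1$, and let $N_t$ be the resulting bound for $\sup_{r\in[t/2,t]}\|Q_r\Phi\|_{C^{l-1}}$. Set
\[
K_0=C_4t^{-1}\log^2(e/t),\qquad K_i=2^iK_0,\qquad n_i=\big\lceil16C_2\log^2K_i\big\rceil .
\]
Then $e^{-n_iK_i}\le\Gamma(K_{i+1})^{-2}$. If the constant $C_4$ is large, Lemma \ref{lem:block} applies to every $K_i$, and
\[
\sum_{i\ge0}\frac{n_i}{K_i}\le C\,\frac{\log^2K_0}{K_0}\le\frac t2 .
\]
Define $t_0=t$ and $t_{i+1}=t_i-n_i/K_i$, so that $t_i\ge t/2$ for all $i$. Applying Lemma \ref{lem:block} $n_i$ times with $K=K_i$ gives
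\[
[Q_{t_i}\Phi]_l\le2\Gamma(K_i)N_t+\Gamma(K_{i+1})^{-2}[Q_{t_{i+1}}\Phi]_l .
\]
By Lemma \ref{lem:flow} the sequence $[Q_{t_i}\Phi]_l$ is bounded. We may therefore iterate indefinitely, and we obtain
\[
[Q_t\Phi]_l\le2N_t\Big(\Gamma(K_0)+\sum_{i\ge1}\Gamma(K_i)^{-1}\Big)\le C\,\Gamma(K_0)N_t .
\]
Since $\log\Gamma(K_0)\le Ct^{-1}\log^4(e/t)$, this is \eqref{main} at order $l$.

\medskip\noindent\textbf{Step 2. Borel data.}
Let $R$ be the bound of Step 1 at order $k+1$. Consider the Borel functions $\Phi$ with $|\Phi|\le1$ and $Q_t\Phi\in\mathfrak B_k(R)$. By dominated convergence and Lemma \ref{lem:compact}, this class is closed under pointwise limits of sequences. By Step 1 and density, it contains all continuous functions bounded by $1$. It therefore contains all Borel functions bounded by $1$. This proves \eqref{main}. The case $U=0$, $k=1$ gives \eqref{TV}.
\end{proof}

\begin{remark}\label{rem:sharp}
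The best constant in \eqref{TV} can be as large as $e^{c/t}$. Take $\kappa=0$, and let the $\sigma_j$ be the fields listed in Assumption \ref{ass:B}. Then $\cA$ is a multiple of $\Delta$, so $\E\hat\mu_t(n)=e^{-c_0|n|^2t}\hat\mu(n)$ for some $c_0>0$. Compare $\mu=1$ with $\mu'=1+e^{-a|n|}\cos(2\pi n\cdot x)$. By \eqref{mubounds}, the $n$-th Fourier coefficient at time $t$ has $L^2$ norm at most $Ce^{-a|n|}$ for both initial data. The Cauchy-Schwarz inequality then gives
\[
\tfrac12e^{-a|n|-c_0|n|^2t}\le Ce^{-a|n|}\,\|P_t(\mu,\cdot)-P_t(\mu',\cdot)\|_{\rm TV}^{1/2}.
\]
Since $\cW_1(\mu,\mu')\le Ce^{-a|n|}$, the best constant is at least $c\exp(a|n|-2c_0|n|^2t)$. For small $t$, choose $|n|$ close to $a/(4c_0t)$.
\end{remark}

\begin{remark}\label{rem:nec}
Both noises are needed. If $\nu=0$, then $\mu_t$ is the image of $\mu$ under a homeomorphism, so the indicator of the set of Dirac masses is invariant under $P_t$. If the $\sigma_j$ are constant and $\kappa=0$, then $|\hat\mu_t(n)|=e^{-4\pi^2\nu|n|^2t}|\hat\mu(n)|$, so the indicator of $\{1\}$ is invariant. Neither function is continuous.
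\end{remark}

\subsection{Regularity of Viscosity Solutions}

\begin{theorem}\label{thm:visc}
Suppose that Assumptions \ref{ass:A} and \ref{ass:B} hold, and let $\lambda\ge0$ and $f\in C^\infty(\cP)$.

\textup{(1)} For every bounded Borel $G$, the value function \eqref{value} is a $C^{1,2}$ solution of \eqref{HJB} on $(0,T)\times\cP$, and $v(t,\cdot)\in C^\infty(\cP)$ for $t<T$.

\textup{(2)} Every continuous viscosity solution of \eqref{HJB} on $(0,T)\times\cP$ has the same regularity and solves the equation classically.
\end{theorem}
\begin{proof}
\textbf{Part 1.} Let $\Phi\in C^2_a$. The process $\mu_t$ is an It\^o process in $\cH_{-2a}$ with bounded coefficients, and $\cP$ is convex. It\^o's formula therefore applies to $\Phi(\mu_t)$ and gives
\[
Q_r\Phi-\Phi=\int_0^rQ_s(\cL+U)\Phi\,ds .
\]
Now let $G$ be bounded and Borel. By Theorem \ref{thm:main}, we can apply this to $\Phi=Q_tG$ for any $t>0$. Thus $t\mapsto Q_tG$ is locally Lipschitz in the supremum norm, with right derivative $(\cL+U)Q_tG$ at each $\mu$. It is also locally bounded in $C^3_a$, so by Lemma \ref{lem:compact} its first two derivatives in $\mu$ are jointly continuous. The right derivative in time is then continuous. Hence $Q_tG$ is of class $C^{1,2}$ for $t>0$, and
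\[
\partial_tQ_tG=(\cL+U)Q_tG .
\]
For $\lambda=0$ this gives (1), once the term $\int P_rf\,dr$ is handled by Lemma \ref{lem:flow}. For $\lambda>0$, the substitution $u=e^{\lambda v}$ turns \eqref{HJB} into $\partial_tu+\cL u+\lambda fu=0$, and (1) follows as well.

\medskip\noindent\textbf{Part 2.} Let $u=v$ if $\lambda=0$, and $u=e^{\lambda v}$ if $\lambda>0$. Then $u$ is a viscosity solution of
\[
\partial_tu+\cL u+Uu+f_0=0,
\]
where $(U,f_0)=(0,f)$ or $(\lambda f,0)$ respectively. Fix $T'<T$ and set
\[
\bar u(t,\cdot)=Q_{T'-t}u(T',\cdot)+\int_0^{T'-t}Q_rf_0\,dr .
\]
By Part 1, $\bar u$ solves the same equation classically on $(0,T')\times\cP$. It is continuous up to $t=T'$, because $Q_rG\to G$ uniformly as $r\to0$ for $G\in C^2_a$, and hence for continuous $G$. We show that $u=\bar u$.

Suppose that $u>\bar u$ at some point $(t_1,\mu_1)$. Fix $t_0\in(0,t_1)$ and $\chi>\sup|U|$. For small $\epsilon>0$, the function $e^{\chi t}(u-\bar u)-\epsilon/(t-t_0)$ has a positive maximum $m$ over $(t_0,T']\times\cP$. Since $\cP$ is compact, it is attained at a point with $t_0<t<T'$. At that point, the subsolution inequality for the test function $\varphi=\bar u+e^{-\chi t}(m+\epsilon/(t-t_0))$ reads
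\[
0\le(U-\chi)(\varphi-\bar u)-\epsilon e^{-\chi t}(t-t_0)^{-2}<0,
\]
which is a contradiction. The inequality $u\ge\bar u$ is symmetric. As $T'$ is arbitrary, (2) follows.
\end{proof}

\subsection{Ergodicity and Propagation of Chaos}
The next lemma is a standard controllability argument.

\begin{lemma}\label{lem:irr}
For every $\mu\in\cP$, every $t>0$ and every nonempty open set $O\subset\cP$, we have $P_t(\mu,O)>0$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the uniform closure of the set of finite compositions of flows of the fields $\pm\sigma_j$. By the Trotter product formulas for sums and commutators, $\mathcal G$ contains the flow of every element of the Lie algebra. By Lemma \ref{lem:lie}, these are all the trigonometric vector fields. By approximation, $\mathcal G$ contains the flow of every smooth time-dependent vector field.

By \eqref{mubounds}, the support of $P_t(\mu,\cdot)$ contains an absolutely continuous measure $\bar\mu$. Choose smooth positive densities $\rho_0$ and $\rho_1$, with $\rho_1\in O$ and with $\rho_0$ close to $\bar\mu$ in total variation. The field $\nabla\Delta^{-1}(\rho_0-\rho_1)/((1-r)\rho_0+r\rho_1)$, $r\in[0,1]$, transports $\rho_0$ to $\rho_1$. Push-forwards do not increase the total variation distance. Hence there is a bounded control $\alpha:[0,1]\to\R^{d_0}$ such that the time-one flow $\phi$ of $\dot x=\sigma_j(x)\alpha^j(r)$ satisfies $\phi_\#\bar\mu\in O$.

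Add the drift $\sigma_j(x)\alpha^j(r/h)/h$ to \eqref{MKV} on $[0,h]$, starting from any $\mu'$. Gronwall's lemma gives $\E\,\cW_1(\mu_h,\phi_\#\mu')\le C_\alpha\sqrt h$ for the modified dynamics. By Girsanov's theorem, the modification does not change which events have positive probability. So there is a neighborhood $O'$ of $\bar\mu$ such that $P_h(\mu',O)>0$ for all $\mu'\in O'$ and all small $h$. By continuity of paths, $P_{t-h}(\mu,O')>0$ for small $h$. The Markov property concludes the proof.
\end{proof}

\begin{theorem}\label{thm:erg}
Suppose that Assumptions \ref{ass:A} and \ref{ass:B} hold. Then $P_t$ has a unique invariant probability measure $\Pi$ on $\cP$. It has full support, and it is equivalent to $P_t(\mu,\cdot)$ for all $t>0$ and $\mu\in\cP$. Moreover, there are $c,C>0$ such that
\[
\sup_{\mu\in\cP}\|P_t(\mu,\cdot)-\Pi\|_{\rm TV}\le Ce^{-ct},\qquad t\ge0 .
\]
\end{theorem}
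\begin{proof}
By \eqref{TV}, there is a ball $O\subset\cP$ on which $P_1\Phi$ has oscillation at most $1/2$, for every Borel $\Phi$ with values in $[0,1]$. The function $P_1\mathbf 1_O$ is continuous by Theorem \ref{thm:main} and positive by Lemma \ref{lem:irr}. It is therefore at least some $c_0>0$ on the compact set $\cP$. Hence $P_2\Phi$ has oscillation at most $c_0/2+(1-c_0)$. So $P_2$ is a strict contraction in total variation, which gives existence, uniqueness and the exponential rate. Lemma \ref{lem:irr} gives full support.

Suppose that $P_t(\mu,A)>0$ for a Borel set $A$. For every $r\in(0,t)$, the continuous function $P_r\mathbf 1_A$ is then positive on a nonempty open set. By Lemma \ref{lem:irr}, $P_{t'}(\mu',A)>0$ for all $\mu'$ and all $t'>r$. Thus all transition probabilities have the same null sets, and by invariance so does $\Pi$.
\end{proof}

Finally, let $\mu^N_t=\frac1N\sum_i\delta_{X^i_t}$ be the empirical measure of the particle system
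\[
dX^i_t=b(X^i_t,\mu^N_t)\,dt+\sqrt{2\nu}\,dB^i_t+\sigma_j(X^i_t)\circ dW^j_t,\qquad1\le i\le N .
\]
The initial positions are deterministic and arbitrary, and $B^1,\dots,B^N,W$ are independent.

\begin{theorem}\label{thm:poc}
Suppose that Assumptions \ref{ass:A} and \ref{ass:B} hold, and let $\Phi\in C^\infty(\cP)$. There are $c,C>0$, independent of $N$ and of the initial positions, such that for all $t\ge0$,
\[
\big|\E\Phi(\mu^N_t)-P_t\Phi(\mu^N_0)\big|\le\frac CN,\qquad\Big|\E\Phi(\mu^N_t)-\int\Phi\,d\Pi\Big|\le\frac CN+Ce^{-ct}.
\]
\end{theorem}
\begin{proof}
For $r\le1$, Lemma \ref{lem:flow} gives $[P_r\Phi]_2\le C$. For $r\ge1$, Theorems \ref{thm:main} and \ref{thm:erg} give
\[
[P_r\Phi]_2=\Big[P_1\Big(P_{r-1}\Phi-\int\Phi\,d\Pi\Big)\Big]_2\le Ce^{-cr}.
\]
On functions of the form $u(\mu^N)$, the generator of the particle system acts as
\[
\cL u(\mu^N)+\frac\nu N\int\tr\partial^2_\mu u(\mu^N)(x,x)\,\mu^N(dx).
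\]
It\^o's formula for $r\mapsto P_{t-r}\Phi(\mu^N_r)$ therefore yields
\[
\big|\E\Phi(\mu^N_t)-P_t\Phi(\mu_0^N)\big|\le\frac CN\int_0^t[P_r\Phi]_2\,dr\le\frac CN .
\]
The second estimate follows from the first and Theorem \ref{thm:erg}.
\end{proof}

\appendix
\section{Technical Proofs in Section \ref{sec:prelim}}

\begin{proof}[\textup{\bf Proof of Lemma \ref{lem:lie}}]
We work in the complexified Lie algebra. For $u,v\in\mathbb C^d$ and $n,n'\in\Z^d$,
\begin{equation}\label{bracket}
[uE_{n'},vE_n]=2\pi\mathrm i\,\big((u\cdot n)v-(v\cdot n')u\big)E_{n+n'} .
\end{equation}
Let $n'=\pm e_l$ and $n\notin\{0,n'\}$. Choose $i,i'$ with $n_i\ne0$ and $(n-n')_{i'}\ne0$. For one of the vectors $u=e_i$, $e_{i'}$ or $e_i+e_{i'}$, both $u\cdot n$ and $u\cdot(n-n')$ are nonzero integers. The equation $(u\cdot n)v-(v\cdot n')u=v'$ then has the solution
\[
v=\frac1{u\cdot n}\Big(v'+\frac{v'\cdot n'}{u\cdot(n-n')}\,u\Big),\qquad|v|\le C|v'| .
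\]
So every field of frequency $n+n'$ is the Lie bracket of $uE_{n'}$ with a field of frequency $n$ and of at most comparable size.

There are finitely many possible fields $uE_{n'}$. By Assumption \ref{ass:B} and the Jacobi identity, each operator $[uE_{n'},\cdot\,]$ is a fixed noncommutative polynomial in the operators $[\sigma_j,\cdot\,]$. Every frequency with $|\cdot|_1\ge3$ can be written as $n+n'$ with $|n|_1$ smaller by one, and then $n\notin\{0,n'\}$. Assertion (1) follows by induction on $|n|_1$.

For (2), the operator $[\sigma_1,\cdot\,]$ multiplies $vE_n$ by $2\pi\mathrm i\,\omega\cdot n$, and these numbers are distinct. Hence the algebra contains each Fourier component of $\sigma_2$. By \eqref{bracket}, the fields $E_{\pm e_l}e_l$ and $E_{\pm2e_l}e_l$ generate $E_{qe_l}e_l$ for all $q\in\Z$. Their Lie brackets with $E_{(i+2)e_l}e_i$ give $E_{qe_l}e_i$ for all $q$ and all $i\ne l$. The remaining frequencies $\pm e_i\pm e_l$, $i\ne l$, are obtained as in the first paragraph. Taking real and imaginary parts gives Assumption \ref{ass:B}.
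\end{proof}

\begin{proof}[\textup{\bf Proof of Lemma \ref{lem:linear}}]
Let $\Theta_t$ be the Fourier multiplier $e^{s(t)|n|}$, and consider the equation satisfied by $y_t=\Theta_t\eta_t$. The $\sigma_j$ have bounded frequencies, and $e^{s(|n|-|n-n'|)}=1+O(|s|)$ for bounded $n'$. Hence $\tilde A_j:=\Theta_tA_j\Theta_t^{-1}=A_j+T_j$, where
\[
\|T_jy\|_0+\|T_j^*y\|_0\le Ca_p\big(\|y\|_0+\|\nabla y\|_0\big).
\]
Since $A_j+A_j^*$ is multiplication by $-\dv\sigma_j$, we have
\[
\|(\tilde A_j+\tilde A_j^*)y\|_0\le C\big(\|y\|_0+a_p\|\nabla y\|_0\big).
\]
The drift of $\|y_t\|_0^2$ contains the following terms:
\begin{itemize}
\item the dissipation $-2\nu\|\nabla y\|_0^2$;
\item the noise terms $\langle y,\tilde A_j^2y\rangle+\|\tilde A_jy\|_0^2=\langle(\tilde A_j+\tilde A_j^*)y,\tilde A_jy\rangle$;
\item a term at most $Cs'\|y\|_0\|\nabla y\|_0$, from the time derivative of $\Theta_t$;
\item a term at most $C\|\nabla y\|_0(R\|y\|_0+\|g_t\|_{s(t)})$, by \eqref{prod}.
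\end{itemize}
For small $a_p$, independently of $R$, their sum is at most
\[
-\nu\|\nabla y\|_0^2+C(1+s'^2)\|y\|_0^2+C\|g_t\|^2_{s(t)} .
\]
The equation for $y$ is therefore linear and coercive in the Sobolev triple $H^1\subset L^2\subset H^{-1}$, and it has a unique variational solution \cite{KR}. Uniqueness for the constant weight $s(0)$ identifies this solution with $\Theta_t\eta_t$.

The volatilities of $\|y_t\|_0^2$ are $\langle y,(\tilde A_j+\tilde A_j^*)y\rangle$. Their contribution to the drift of $\|y_t\|_0^q$ is thus at most $C_p\|y\|_0^{q-2}(\|y\|_0^2+a_p^2\|\nabla y\|_0^2)$. The dissipation absorbs the gradient term if $a_p$ is small enough in terms of $p$. The drift of $\|y_t\|_0^q$ is then at most $C(1+s'^2)\|y_t\|_0^q+C\|g_t\|^q_{s(t)}$. Localization and Gronwall's lemma give the estimate.
\end{proof}

\begin{proof}[\textup{\bf Proof of Lemma \ref{lem:flow}}]
All norms in this proof are those of $\cH_{-2a}$. Put $\eta^{\{i\}}_t=J_t\eta_i$. For a set $I$ of at least two indices, let $\eta^I_t$ solve \eqref{lin} with zero initial value and source $\sum\cB(\eta^{I'}_t,\eta^{I\setminus I'}_t)$, where the sum is over nonempty proper subsets $I'$ of $I$. By \eqref{prod}, $\cB(\eta,\eta')$ is the divergence of a field of norm at most $C\|\eta\|\|\eta'\|$. Lemma \ref{lem:linear} and induction therefore bound $\eta^I_t$ in $L^{p/|I|}$ by $C\prod_{i\in I}\|\eta_i\|$.

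Let $\mu'_t$ start from $\mu'\in\cP$, and set $\eta_0=\mu'-\mu$. The difference $\mu'_t-\mu_t$ solves the equation of Lemma \ref{lem:linear} with $c_t=-b(\cdot,\mu'_t)$, $H_t\eta=-\mu_tb(\cdot,\eta)$ and $g=0$. So it is $O(\|\eta_0\|)$ in $L^p$. Next, $\mu'_t-\mu_t-J_t\eta_0$ solves \eqref{lin} with zero initial value and source $\cB(\mu'_t-\mu_t,\mu'_t-\mu_t)$. So it is $O(\|\eta_0\|^2)$ in $L^{p/2}$. The same subtraction and induction on $|I|$ give, for $\|\eta_i\|\le1$, $i\in I$,
\begin{align*}
\eta^I_t(\mu')-\eta^I_t(\mu)&=O(\|\eta_0\|)&&\text{in }L^{p/(|I|+1)},\\
\eta^I_t(\mu')-\eta^I_t(\mu)-\eta_t^{I\cup\{0\}}(\mu)&=O(\|\eta_0\|^2)&&\text{in }L^{p/(|I|+2)} .
\end{align*}
These estimates are uniform in $t\le1$. The derivatives of $\Phi$ and $U$ are uniformly continuous on the compact set $\cP$. We may therefore differentiate $\E[w_t\Phi(\mu_t)]$ up to $k$ times under the expectation by the chain rule, and the resulting forms are continuous in $\mu$. The only term that contains $D^k\Phi$ is $\E[w_tD^k\Phi(\mu_t)(J_t\eta_1,\dots,J_t\eta_k)]$. By H\"older's inequality, all other terms are bounded by $C\|\Phi\|_{C^{k-1}}\prod_i\|\eta_i\|$.
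\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCEQTZ} E.~Bayraktar, H.~Cheung, I.~Ekren, J.~Qiu, H.~M. Tai, and X.~Zhang. Viscosity solutions of fully second-order HJB equations in the Wasserstein space. arXiv:2501.01612, 2025.
\bibitem{BEHZ25} E.~Bayraktar, I.~Ekren, X.~He, and X.~Zhang. Comparison for semi-continuous viscosity solutions for second order PDEs on the Wasserstein space. arXiv:2504.18697, 2025.
\bibitem{BEHZ26} E.~Bayraktar, I.~Ekren, X.~He, and X.~Zhang. A comparison principle for Wasserstein PDEs with state- and law-dependent common noise. arXiv:2606.04377, 2026.
\bibitem{BEZ} E.~Bayraktar, I.~Ekren, and X.~Zhang. Comparison of viscosity solutions for a class of second order PDEs on the Wasserstein space. arXiv:2309.05040, 2023.
\bibitem{Bismut} J.-M. Bismut. Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions. \emph{Z. Wahrsch. Verw. Gebiete}, 56, 1981.
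\bibitem{BD} M.~Bou\'e and P.~Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.}, 26, 1998.
\bibitem{BLPR} R.~Buckdahn, J.~Li, S.~Peng, and C.~Rainer. Mean-field stochastic differential equations and associated PDEs. \emph{Ann. Probab.}, 45, 2017.
\bibitem{CW} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 8, 2001.
\bibitem{CDLL} P.~Cardaliaguet, F.~Delarue, J.-M. Lasry, and P.-L. Lions. \emph{The Master Equation and the Convergence Problem in Mean Field Games}. Princeton University Press, 2019.
\bibitem{CD} R.~Carmona and F.~Delarue. \emph{Probabilistic Theory of Mean Field Games with Applications II}. Springer, 2018.
\bibitem{CF} P.-E. Chaudru de Raynal and N.~Frikha. Well-posedness for some non-linear SDEs and related PDE on the Wasserstein space. \emph{J. Math. Pures Appl.}, 159, 2022.
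\bibitem{CN} J.-M. Coron and H.-M. Nguyen. Null controllability and finite time stabilization for the heat equations with variable coefficients in space in one dimension via backstepping approach. \emph{Arch. Ration. Mech. Anal.}, 225, 2017.
\bibitem{CM} D.~Crisan and E.~McMurray. Smoothing properties of McKean-Vlasov SDEs. \emph{Probab. Theory Related Fields}, 171, 2018.
\bibitem{DZ} G.~Da Prato and J.~Zabczyk. \emph{Ergodicity for Infinite Dimensional Systems}. Cambridge University Press, 1996.
\bibitem{DJS} S.~Daudin, J.~Jackson, and B.~Seeger. Well-posedness of Hamilton-Jacobi equations in the Wasserstein space: non-convex Hamiltonians and common noise. \emph{Comm. Partial Differential Equations}, 50, 2025.
\bibitem{DH} F.~Delarue and W.~R.~P. Hammersley. Rearranged stochastic heat equation. \emph{Probab. Theory Related Fields}, 191, 2025.
\bibitem{DO} F.~Delarue and Y.~Ouknine. Intrinsic regularization by noise for $1d$ mean field games. arXiv:2401.13844, 2024.
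\bibitem{DTM} F.~Delarue, E.~Tanr\'e, and R.~Maillet. Ergodicity of some stochastic Fokker-Planck equations with additive common noise. Preprint, 2024.
\bibitem{DT} F.~Delarue and A.~Tse. Uniform in time weak propagation of chaos on the torus. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 61, 2025.
\bibitem{DM} M.~F. Djete and M.~Martini. W-BSDEs with common noise: well-posedness, characterization, and consequences. arXiv:2610.06593, 2026.
\bibitem{EH} J.-P. Eckmann and M.~Hairer. Uniqueness of the invariant measure for a stochastic PDE driven by degenerate noise. \emph{Comm. Math. Phys.}, 219, 2001.
\bibitem{HM06} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier-Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.}, 164, 2006.
\bibitem{HM11} M.~Hairer and J.~C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.}, 16, 2011.
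\bibitem{Hor} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119, 1967.
\bibitem{KR} N.~V. Krylov and B.~L. Rozovskii. Stochastic evolution equations. \emph{J. Soviet Math.}, 16, 1981.
\bibitem{KS} S.~Kusuoka and D.~Stroock. Applications of the Malliavin calculus, II. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 32, 1985.
\bibitem{LR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations}, 20, 1995.
\bibitem{Marx1} V.~Marx. Infinite-dimensional regularization of McKean-Vlasov equation with a Wasserstein diffusion. arXiv:2002.10157, 2020.
\bibitem{Marx2} V.~Marx. A Bismut-Elworthy inequality for a Wasserstein diffusion on the circle. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 10, 2022.
\bibitem{Miller} L.~Miller. A direct Lebeau-Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14, 2010.
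\bibitem{Norris} J.~Norris. Simplified Malliavin calculus. In \emph{S\'eminaire de Probabilit\'es XX}. Springer, 1986.
\bibitem{NP} I.~Nourdin and G.~Poly. Convergence in total variation on Wiener chaos. \emph{Stochastic Process. Appl.}, 123, 2013.
\bibitem{Ocone} D.~Ocone. Stochastic calculus of variations for stochastic partial differential equations. \emph{J. Funct. Anal.}, 79, 1988.
\end{thebibliography}
\end{document}
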